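\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\A}{\mathcal A}
\newcommand{\Eis}{\mathrm{Eis}}
\begin{document}

\title[Quantum unique ergodicity, uniformly in the level]{Quantum Unique Ergodicity for $\Gamma_0(N)\backslash\mathbb H$,\\ uniformly in the level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the mass of Maass cusp forms on the surfaces $X_N=\Gamma_0(N)\backslash\mathbb H$ when the surface grows together with the eigenvalue. All integrals over $X_N$ and over $Y_N=\Gamma_0(N)\backslash PSL_2(\mathbb R)$ are taken against the invariant probability measure $\vol$, and $\|\cdot\|$ is the $L^2$ norm. By a Hecke--Maass form of level $N$ we mean a cusp form $\phi$ of weight zero, with any character $\chi$ modulo $N$, which has norm $1$, has Laplace eigenvalue $\frac14+r^2$, and is an eigenfunction of $T_n$ whenever $(n,N)=1$. Oldforms are allowed. The Quantum Unique Ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that $|\phi|^2\to1$ weakly when $N$ is fixed and $r\to\infty$. Lindenstrauss \cite{Li} proved this up to a possible loss of mass in the cusps. Soundararajan \cite{So} excluded that loss for $N=1$, and noted that his method applies to other congruence groups. Their theorem also holds for the micro-local lift $\tilde\mu_\phi$, a probability measure on $Y_N$ whose definition is recalled in \S2. For $N=1$ a logarithmic rate has recently been found by Huang, Thorner and Zenz independently (see \cite{Hu}, \cite{Zn}), and the fourth moment of $\phi$ is evaluated in \cite{Fo}.

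When $N$ varies, equidistribution of individual forms has been studied by pushing their mass down to the fixed surface $X_1$. Nelson \cite{Ne} and Nelson, Pitale and Saha \cite{NPS} treat holomorphic newforms in this way, and an analog for Maass forms is announced in \cite[Remark 1.5]{Hu}. The push-forward adds up the $N$ or more sheets of the covering $X_N\to X_1$, so it cannot tell whether half of them are empty. Equidistribution on a growing surface itself has been proved for most eigenfunctions in a spectral window (see \cite{LS}, \cite{ABL}). We prove it for every Hecke--Maass form, for levels as large as any power of the eigenvalue. The main case is that of prime $N$.

\begin{theorem}
Fix $A\ge1$. Let $\phi$ be a Hecke--Maass form whose level $N$ is square-free, has at most $A$ prime factors, and satisfies $N\le r^A$. Then, as $r\to\infty$,
$$
\int_{Y_N}f\,d\tilde\mu_\phi=\int_{Y_N}f+o(1),
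$$
uniformly in $N$, in $\phi$, and in all $1$-Lipschitz functions $f$ on $Y_N$ with $|f|\le1$. In particular, if $C$ is a subset of the standard fundamental domain for $SL_2(\mathbb Z)$ whose boundary has area zero, then
\begin{equation}\label{sheets}
\sum_{\gamma\in\Gamma_0(N)\backslash SL_2(\mathbb Z)}\Big|\int_{\gamma C}|\phi|^2-\vol(\gamma C)\Big|=o(1).
\end{equation}
\end{theorem}

Thus almost every sheet receives its share of the mass, and that share is equidistributed on the sheet. The case $N=1$ is Theorem 1 of \cite{So}, and the results of \cite{Li} and \cite{So} are among our inputs.

To judge the range of $N$, take a newform with trivial character. By the triple product formula \cite{Wa}, the variance of the mass of a unit ball, relative to its mean, is roughly $1/r$ times an average of about $N$ central $L$-values. A subconvex bound with a small saving would therefore allow $N$ to be only a small power of $r$. The Lindel\"of hypothesis, with its loss of $(Nr)^\epsilon$, leads to the range $N\le r^A$ that is obtained here unconditionally.

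One expects Theorem 1 to hold with no condition on $N$. We have not proved this, and we obtain no rate of convergence. For all square-free levels and all eigenvalues we can prove the following weaker statement.

\begin{proposition}
Fix $\delta>0$. Let $N$ be square-free, and let $S\subset X_N$ be a measurable set whose $1$-neighborhood has volume at most $N^{-\delta}$. Then $\int_S|\phi|^2\to0$ as $N\to\infty$, uniformly in $S$ and in all Hecke--Maass forms $\phi$ of level $N$.
\end{proposition}

Both results come from an estimate for Hecke operators acting on non-negative functions. For $d\mid N$ let $\pi_d:Y_N\to Y_1$ be the covering induced by $z\mapsto dz$. Let $E_d$ be the orthogonal projection of $L^2(Y_N)$ which averages over the fibers of $\pi_d$, and let $\omega(N)$ be the number of prime factors of $N$. Fix a smooth $W\ge0$ supported in $[1,2]$ with $\int W=1$. For large $P$ and primes $p\nmid N$ put
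$$
w_p=c\,\frac{\log p}{p\log P}\,W\Big(\frac{\log p}{\log P}\Big),\qquad \A=\sum_{p\nmid N}w_p(T_p+T_{p^2}),
$$
where $c$ is chosen so that $\sum w_p=1$. The $T_n$ are normalized so that the Ramanujan bound for $T_p$ is $2$.

\begin{theorem}
Fix $0<\delta\le1$. Let $Q\to\infty$, let $N\le Q$ be square-free, and put $P=Q^{\delta/10}$. Suppose that $\psi\ge0$ is a function on $Y_N$ with
$$
\|\psi\|\le1,\qquad\|\nabla\psi\|\le Q,\qquad\int\psi\le Q^{-\delta},\qquad\max_{d\mid N}\|E_d\psi\|=o\big(7^{-\omega(N)}\big).
$$
Then $\|\A\psi\|=o(1)$.
\end{theorem}

The last hypothesis removes the continuous spectrum. Some such condition is needed, since a function of $y$ alone which is supported high in the cusp of $Y_1$ has $\langle T_{p^2}\psi,\psi\rangle\ge\|\psi\|^2$. The bound on $\omega(N)$ in Theorem 1 is used only to verify this hypothesis.

Under the Riemann hypothesis for automorphic $L$-functions, $\A$ would be small on every relevant cusp form, and Theorem 3 would be immediate. Unconditionally there may be a bounded number of exceptional forms, and we must show that $\psi$ cannot correlate with them. If it did, they would drop by a factor of about $\sqrt p$ from a point to most of its Hecke neighbors, as $\sqrt y$ does in a cusp. Complex powers would then imitate a whole family of Eisenstein series, and would produce too many zeros of $L$-functions near the line $\operatorname{Re}s=1$.

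The use of Hecke operators to keep mass off small sets goes back to \cite{RS}, and was developed by Bourgain and Lindenstrauss \cite{BL} and by Silberman and Venkatesh \cite{SV}. Those arguments count the Hecke returns of sets of a special shape. In Theorem 3 the shape is arbitrary.

\section{Deducing Theorem 1 and Proposition 2 from Theorem 3}

Write $G=PSL_2(\mathbb R)$, $K=PSO(2)$ and $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. Let $R(g)$ denote right translation by $g$, and $R(k)$ its average against a density $k$. Distances, $\nabla$ and $C^j$ norms are defined by a fixed basis of left-invariant vector fields. For $(n,N)=1$ and a function $h$ on $Y_N$,
$$
T_nh(g)=\frac1{\sqrt n}\sum_{ad=n}\ \sum_{b\bmod d}h\Big(\frac1{\sqrt n}\begin{pmatrix}a&b\\0&d\end{pmatrix}g\Big).
$$
These operators are self-adjoint, preserve positivity, and commute with $R(g)$ and with $E_d$. For forms with a character, the same formula has coefficients of modulus one.

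Let $\lambda(n)$ be the Hecke eigenvalues of $\phi$. Since $\lambda(p^2)=\lambda(p)^2-\chi(p)$, we have $|\lambda(p)|+|\lambda(p^2)|\ge1$. So the absolute value $F$ of any function with these eigenvalues satisfies
\begin{equation}\label{super}
F\le(T_p+T_{p^2})F\qquad(p\nmid N).
\end{equation}
By Minkowski's inequality, \eqref{super} passes from $F$ to $(R(k)F^2)^{1/2}$ for any $k\ge0$. It also passes to $(E_dF^2)^{1/2}$, because each Hecke edge in $Y_1$ lifts to a bijection between the fibers over its ends. If $F$ satisfies \eqref{super} and $\|F\|=1$, then for every $\psi\ge0$
\begin{equation}\label{amp}
\langle\psi,F\rangle\le\langle\psi,\A F\rangle=\langle\A\psi,F\rangle\le\|\A\psi\|.
\end{equation}

We use Zelditch's lift \cite{Ze} in the positive form due to Wolpert \cite{Wo} and Lindenstrauss \cite{Li1}. Suppose that $r\ge1$, and put $s=\frac12+ir$ and $X^\pm=\frac12\left(\begin{smallmatrix}1&\pm i\\\pm i&-1\end{smallmatrix}\right)$. The representation of $G$ generated by $\phi$ has an orthonormal basis of vectors $\phi_j$ of weight $2j$, with $\phi_0=\phi$ and $X^\pm\phi_j=(s\pm j)\phi_{j\pm1}$. With $M=[\sqrt r]$, set
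$$
v=\frac1{\sqrt{2M+1}}\sum_{|j|\le M}\phi_j,\qquad\tilde\mu_\phi(f)=\int_{Y_N}f|v|^2.
$$
Then $v$ has the Hecke eigenvalues $\lambda(n)$, and $\|v\|=1$ and $\|\nabla v\|\ll r$. The next lemma is standard, and we include the proof to show that it is uniform in $N$.

\begin{lemma}\label{lift}
If $f$ is a function on $X_N$ then $\tilde\mu_\phi(f)=\int f|\phi|^2+O(r^{-1/2}\|f\|_{C^1})$. If $f$ is a function on $Y_N$ and $t\ge0$ then
$$
\tilde\mu_\phi(R(a_t)f)=\tilde\mu_\phi(f)+O\big(r^{-1/2}e^{6t}\|f\|_{C^6}\big).
$$
The implied constants are absolute.
\end{lemma}

\begin{proof}
Suppose first that $f$ has weight $2m$, and put $J_j=\langle f\phi_j,\phi_{j+m}\rangle$. The adjoint of $X^\pm$ is $-X^\mp$, so integration by parts gives
\begin{align*}
\langle(X^+f)\phi_j,\phi_{j+m+1}\rangle&=(s+j+m)J_j-(s+j)J_{j+1},\\
\langle(X^-f)\phi_1,\phi_m\rangle&=(1-s)J_0+(s-1-m)J_1.
\end{align*}
The first identity shows that $J_{j+1}-J_j\ll(1+|m|)\|f\|_{C^1}/r$. Hence
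\begin{equation}\label{J}
\tilde\mu_\phi(f)=J_i+O\big((1+|m|)r^{-1/2}\|f\|_{C^1}\big)\qquad(i=0,1),
\end{equation}
and the case $m=i=0$ is our first assertion.

For $j=0$ the right sides of the two identities add up to $(m+1)(J_0-J_1)$. Applying \eqref{J} to $X^+f$ and $X^-f$, we obtain
$$
\tilde\mu_\phi\big((X^++X^-)f\big)\ll(1+|m|)^2r^{-1/2}\|f\|_{C^2}.
$$
The weight $2m$ component of a general $f$ has $C^2$ norm $\ll(1+|m|)^{-4}\|f\|_{C^6}$. So for general $f$ the left side is $\ll r^{-1/2}\|f\|_{C^6}$. Now $\frac12(X^++X^-)$ generates $a_t$, and $\|R(a_t)f\|_{C^6}\ll e^{6t}\|f\|_{C^6}$. Integration in $t$ gives the second assertion.
\end{proof}

The height of a point of $Y_1$ is the largest imaginary part of its representatives.

\begin{lemma}\label{cusp}
Let $N$ be square-free, let $d\mid N$ and $T\ge1$, and let $u$ be $\phi$ or $v$. The integral of $|u|^2$ over the set where $\pi_d(x)$ has height greater than $T$ is $\ll125^{\omega(N)}T^{-1/3}$.
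\end{lemma}

\begin{proof}
Put $S(x)=\sum_{n\le x,\,(n,N)=1}|\lambda(n)|^2$. Let $f$ be the function with $f(1)=1$ and $f(m)f(n)=\sum_{e\mid(m,n)}f(mn/e^2)$ which has $f(p)=\chi(p)^{-1/2}\lambda(p)$ for $p\nmid N$ and $f(p)=0$ for $p\mid N$. Then
$$
S^*(x):=\sum_{n\le x}|f(n)|^2=\sum_{m\mid N^\infty}S(x/m^2).
$$
For any $f$ obeying these relations, Theorem 3 of \cite{So} gives $S^*(x/y)\le10^8(1+\log y)y^{-1/2}S^*(x)$ for $y\ge1$. In particular $S^*(x/y)\le C_0y^{-1/3}S^*(x)$ with an absolute constant $C_0$. The terms with $m>m_0$ therefore contribute at most
$$
C_0m_0^{-1/3}\prod_{p\mid N}(1-p^{-1/3})^{-1}S^*(x)\le C_0m_0^{-1/3}5^{\omega(N)}S^*(x).
$$
Taking $m_0=(2C_05^{\omega(N)})^3$ we find that $S^*(x)\le2m_0S(x)$, and so
\begin{equation}\label{S}
S(x/T)\ll125^{\omega(N)}T^{-1/3}S(x).
\end{equation}

We now follow \cite[\S2]{So}. The set in the lemma is a disjoint union of one region at each cusp of $Y_N$. As $N$ is square-free, an Atkin--Lehner operator carries any cusp to $\infty$, and it carries $\phi$ to a Hecke--Maass form with the same $|\lambda(n)|$ (see \cite{AL}). So it suffices to consider a region $0\le x<1$, $y>Ty_0$, with $y_0$ independent of $T$. By Parseval's formula its mass is
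$$
\sum_{n\ne0}|\rho(n)|^2\int_{|n|Ty_0}^\infty V_{\operatorname{sgn}n}(t)\,dt.
$$
Here $V_\pm\ge0$ do not depend on $n$, and $\rho(n)$ is the coefficient of $\sqrt yK_{ir}(2\pi|n|y)e^{2\pi inx}$ in $\phi$. We have $|\rho(\pm mn)|=|\rho(\pm m)\lambda(n)|$ when $m\mid N^\infty$ and $(n,N)=1$. Thus the mass equals
$$
\sum_\pm\sum_{m\mid N^\infty}|\rho(\pm m)|^2\int_0^\infty S\Big(\frac t{mTy_0}\Big)V_\pm(t)\,dt.
$$
By \eqref{S} this is $\ll125^{\omega(N)}T^{-1/3}$ times its value at $T=1$. The values at $T=1$, summed over the cusps, are at most $1$.
\end{proof}

\begin{lemma}\label{push}
Let $r\to\infty$, with $N$ square-free, $\omega(N)\le A$ and $d\mid N$. Then the push-forward of $\tilde\mu_\phi$ under $\pi_d$ tends weakly to $\vol$ on $Y_1$.
\end{lemma}

\begin{proof}
We use Theorem 1.1 of Lindenstrauss \cite{Li}: an $a_t$-invariant probability measure on $Y_1$ equals $\vol$ if it is recurrent along the Hecke trees of some prime and almost all of its ergodic components have positive entropy. Let $\nu$ be a weak limit of the push-forwards. By Lemmas \ref{lift} and \ref{cusp} it is an invariant probability measure. The other two hypotheses are checked as in \cite{Li}, \cite{BL} and \cite{SV}.

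After passing to a subsequence, some fixed prime $p$ divides none of the levels. Up to factors of modulus one, the restriction of $v$ to a Hecke tree at $p$ is an eigenfunction of the adjacency operator with real eigenvalue. Let $\Sigma_n$ denote summation over the ball of radius $n$ in the tree. Lemma 8.3 of \cite{Li} states that such eigenfunctions satisfy $\Sigma_n|v|^2\gg n|v|^2$. Hence $\int\Sigma_n1_B\,d\nu\gg n\,\nu(B)$ for every Borel set $B$. If no tree has more than $m$ vertices in $B$, then $\Sigma_n1_B\le m$, and so $\nu(B)=0$. Given any Borel set, we may apply this to the subset of points whose tree meets it at most $m$ times, for each $m$. This proves recurrence.

Let $B_\epsilon$ be the set of elements of $G$ whose diagonal entries are less than $2$, and whose other entries are less than $\epsilon$, in absolute value. As in \cite{BL}, the entropy condition follows from the bound $\nu(xB_\epsilon)\ll\epsilon^{1/9}$ for $x$ in any fixed compact subset of $G$.

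To prove this bound, let $\epsilon$ be small and $n\le\epsilon^{-1/2}$. Consider the integer matrices $\gamma$ of determinant $n$ with $x^{-1}\gamma x/\sqrt n\in B_\epsilon B_\epsilon^{-1}$. For two of them the integer matrix $\gamma\gamma'-\gamma'\gamma$ is $O(n\epsilon)$, so they commute. If $\gamma$ is not scalar, then the traceless part of $x^{-1}\gamma x$ has size $\gg1$ and off-diagonal entries $O(\epsilon\sqrt n)$, so $\gamma$ has distinct real eigenvalues. Our matrices may thus be viewed as integers of norm $n$ in one real quadratic field, or in $\mathbb Q\times\mathbb Q$, with both conjugates $O(\sqrt n)$. Their number is at most a constant times the number of divisors of $n$.

Put $F=(E_d|v|^2)^{1/2}$, viewed on $Y_1$, and $\psi=F1_{xB_\epsilon}$. When $n$ has boundedly many divisors, the count above and Schur's test give $\langle T_n\psi,\psi\rangle\ll n^{-1/2}\|\psi\|^2$. Let $L=\frac12\epsilon^{-1/8}$, and let $\mathcal T$ be the sum of $T_q+T_{q^2}$ over the $J\asymp L/\log L$ primes $q\nmid N$ in $(L,2L]$. By the Hecke relations, $\mathcal T^2$ is a sum of $O(J^2)$ operators $T_n$ with $n>L^2$, and $O(J)$ others. Every $n$ that occurs is at most $\epsilon^{-1/2}$ and has at most nine divisors. So \eqref{super} gives
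$$
J\|\psi\|^2\le\langle\mathcal T\psi,F\rangle\le\|\mathcal T\psi\|\ll J^{1/2}\|\psi\|.
$$
Hence $\|\psi\|^2\ll1/J\ll\epsilon^{1/9}$, and this bound passes to $\nu$.
\end{proof}

Write $f_T=\frac1T\int_0^TR(a_t)f\,dt$. We need a large deviation bound for the geodesic flow which is uniform in $N$. Its proof adapts Gillman's bound for walks on expanders \cite{Gi}.

\begin{lemma}\label{dev}
Let $f$ be a real function on $Y_N$ with $\int f=0$, $|f|\le1$ and $\|f\|_{C^1}\le B$, and let $0<\eta\le1$. Then $\vol\{f_T>\eta\}\ll e^{-\alpha T}$, where $\alpha>0$ and the implied constant depend only on $B$ and $\eta$.
\end{lemma}

\begin{proof}
Let $\epsilon$ be small in terms of $B$ and $\eta$. Let $\kappa$ be a smooth symmetric probability density on $K$, supported within $\epsilon$ of the identity. By Selberg's bound $\lambda_1\ge\frac3{16}$, the matrix coefficients of unit $K$-eigenvectors of mean zero decay uniformly in $N$ and in the weights (see \cite{CHH}). The Fourier coefficients of $\kappa$ are summable. So we may fix $\ell\ge1$, independent of $N$, such that $R(\kappa)R(a_\ell)R(\kappa)$ has norm at most $\frac12$ on functions of mean zero.

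Choose $x_0$ according to $\vol$, and put $x_{i+1}=x_ia_\ell k_ik_i'$, where the $k_i$ and $k_i'$ are independent with density $\kappa$. For $0<\beta\le\frac1{10}$ we have
$$
\mathbb E\exp\Big(\beta\sum_{i<n}f_\ell(x_i)\Big)=\langle\mathcal Q^n1,1\rangle,\qquad\mathcal Q=R(\kappa)\,e^{\beta f_\ell}R(a_\ell)R(\kappa).
$$
Split $L^2(Y_N)$ into the constants and their complement. The diagonal blocks of $\mathcal Q$ have norms at most $1+\beta^2$ and $\frac12+2\beta$, and the other two blocks have norm at most $2\beta$. Therefore $\|\mathcal Q\|\le1+15\beta^2$. Taking $\beta=\eta/120$, we see that $\frac1n\sum_{i<n}f_\ell(x_i)>\eta/4$ with probability at most $e^{-n\eta^2/960}$.

Our path is a broken geodesic with sides of length $\ell$, turning through angles $O(\epsilon)$. By the shadowing lemma in $\mathbb H$, it stays within $O(\epsilon)$ of a true geodesic in position and direction, with a time shift $O(\epsilon)$ on each side. So there is $b\in G$, depending only on the $k_i$ and $k_i'$, such that
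$$
\Big|f_{n\ell}(x_0b)-\frac1n\sum_{i<n}f_\ell(x_i)\Big|\le\frac\eta4.
$$
The point $x_0b$ is again distributed according to $\vol$, whence $\vol\{f_{n\ell}>\eta/2\}\le e^{-n\eta^2/960}$. Finally take $n=[T/\ell]$ and note that $f_T=f_{n\ell}+O(\ell/T)$.
\end{proof}

\begin{proof}[Proof of Proposition 2]
We may assume that $\delta\le1$. Fix a smooth real bi-$K$-invariant function $k$, supported within hyperbolic distance $\frac14$ of the origin, with $\int k^2=1$. Put $F=(R(k^2)|\phi|^2)^{1/2}$. Then $F$ satisfies \eqref{super} and $\|F\|=1$. Differentiating $k^2$ and using the Cauchy--Schwarz inequality gives $\|\nabla F\|\ll1$.

Let $S_t$ be the $t$-neighborhood of $S$. Choose $0\le\Theta\le1$ with bounded gradient, equal to $1$ on $S_{1/4}$ and supported in $S_{1/2}$. Put $\psi=F\Theta$. Then
$$
\int_S|\phi|^2\le\langle\psi,F\rangle,\qquad\|\nabla\psi\|\ll1,\qquad\int\psi\le N^{-\delta/2}.
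$$
By the Cauchy--Schwarz inequality on each fiber,
\begin{equation}\label{fiber}
\|E_d\psi\|^2\le\int E_d(F^2)\,E_d(\Theta^2).
\end{equation}
At points of height at most $T$ we have $E_d(\Theta^2)\le R(k^2)E_d1_{S_1}\ll TN^{-\delta}$. By Lemma \ref{cusp}, the remaining points contribute $\ll125^{\omega(N)}T^{-1/3}$ to \eqref{fiber}. The choice $T=N^{\delta/2}$ gives $\|E_d\psi\|^2\le N^{-\delta/6+o(1)}$. So Theorem 3 applies, with $Q=N$ and with $\delta/2$ in place of $\delta$. The result follows from \eqref{amp}.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Suppose that the first assertion fails along a sequence of triples $(N,\phi,f)$. We smooth $f$ by a fixed right convolution, take a real or imaginary part, subtract the mean and rescale. We may then assume that $f$ is real and that, for a fixed $\eta>0$,
$$
\int f=0,\qquad|f|\le1,\qquad\|f\|_{C^6}\ll1,\qquad\tilde\mu_\phi(f)\ge4\eta.
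$$
Put $T=\frac1{20}\log r$. By Lemma \ref{lift} we have $\tilde\mu_\phi(f_T)\ge3\eta$ for large $r$, and so $\tilde\mu_\phi\{f_T\ge2\eta\}\ge\eta$.

Fix a smooth $\theta:\mathbb R\to[0,1]$ which vanishes below $\eta$ and equals $1$ above $2\eta$. Put $F=|v|$, $\Theta=\theta(f_T)$ and $\psi=F\Theta$. Using Lemma \ref{dev}, we have
$$
\langle\psi,F\rangle\ge\eta,\qquad\|\nabla\psi\|\ll r,\qquad\int\psi\le\vol\{f_T>\eta\}^{1/2}\ll r^{-\alpha/40}.
$$

Next we bound $E_d\psi$. Fix $T_0\ge1$ and put $h=E_d(f_{T_0}^2)$, so that $\|h\|_{C^6}\ll_{T_0}1$. Since $f_T=(f_{T_0})_T+O(T_0/T)$, we have
$$
\eta^2\Theta^2\le f_T^2\le(f_{T_0}^2)_T+o(1).
$$
Applying \eqref{fiber}, Lemma \ref{lift} and Lemma \ref{push} in turn gives
$$
\eta^2\|E_d\psi\|^2\le\tilde\mu_\phi(h_T)+o(1)=\tilde\mu_\phi(h)+o(1)=\|f_{T_0}\|^2+o(1).
$$
In the last step $h$ varies along the sequence. This is harmless, because it comes from a bounded equicontinuous family on $Y_1$, and weak convergence of probability measures is uniform on such families. By Lemma \ref{dev} applied to $\pm f$, we have $\|f_{T_0}\|\to0$ as $T_0\to\infty$, uniformly along the sequence. Therefore $\max_d\|E_d\psi\|=o(1)$.

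Since $\omega(N)\le A$, Theorem 3 now applies with $Q=r^{A+1}$ and a small fixed $\delta$. By \eqref{amp} we obtain $\eta\le\|\A\psi\|=o(1)$, which is a contradiction.

To prove \eqref{sheets}, choose a smooth $0\le h\le1$, compactly supported in the interior of $C$, with $\int_{X_1}(1_C-h)\le\epsilon$. Let $h_\gamma$ be its copy on $\gamma C$. For every choice of signs, $\sum_\gamma\pm h_\gamma$ has $C^1$ norm $O_{C,\epsilon}(1)$. So the first assertion and Lemma \ref{lift} give
$$
\sum_\gamma\Big|\int h_\gamma(|\phi|^2-1)\Big|=o(1).
$$
The push-forward of $|\phi|^2\vol$ to $X_1$ tends weakly to $\vol$, and the boundary of $C$ is null. Replacing each $h_\gamma$ by $1_{\gamma C}$ therefore changes the sum by at most $2\epsilon+o(1)$. As $\epsilon$ is arbitrary, \eqref{sheets} follows.
\end{proof}

\section{Preliminaries for the proof of Theorem 3}

From now on $Q$, $N$ and $P$ are as in Theorem 3, and implied constants may depend on $\delta$. At most $10/\delta$ primes in $[P,P^2]$ divide $N$, so the constant in the definition of $w_p$ is $c=1+o(1)$.

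The space $L^2(Y_N)$ is the orthogonal sum of the constants, the continuous spectrum, and subspaces indexed by the cuspidal automorphic representations $\pi$ of $PGL_2$ over $\mathbb Q$ of conductor dividing $N$. On the subspace indexed by $\pi$, the operator $T_n$ acts by a scalar $\lambda_\pi(n)$. Let $\mathcal F$ be the set of those $\pi$ whose Casimir eigenvalue is at most $Q^{10}$ in absolute value. We decompose a function $h$ as
\begin{equation}\label{dec}
h=\int h+h_{\Eis}+\sum_{\pi\in\mathcal F}h_\pi+h_{\mathrm{high}},\qquad\text{where}\quad\|h_{\mathrm{high}}\|\ll Q^{-5}\|\nabla h\|.
\end{equation}
To see the last bound, note that the Casimir operator $\Omega$ satisfies $|\langle\Omega u,u\rangle|\ll\|\nabla u\|^2$. Apply this to the parts of $h_{\mathrm{high}}$ on which $\Omega$ is positive and negative. All these projections commute with $G$, so they do not increase $\|\nabla h\|$.

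\begin{lemma}\label{eis}
For every $h\in L^2(Y_N)$ we have $\|h_{\Eis}\|\le7^{\omega(N)}\max_{d\mid N}\|E_dh\|$.
\end{lemma}

\begin{proof}
Since $N$ is square-free, every Eisenstein series on $Y_N$ is a combination of pull-backs from $Y_1$ under the maps $\pi_d$ (see, for example, \cite{Yo}). Consider the map $J(e)=\sum_{d\mid N}e_d\circ\pi_d$, where each $e_d$ lies in the continuous spectrum of $Y_1$. Its image is dense in the continuous spectrum of $Y_N$.

The pair $(\pi_d,\pi_{d'})$ defines the Hecke correspondence of index $dd'/(d,d')^2$. Hence
$$
J^*J=\bigotimes_{p\mid N}\begin{pmatrix}1&\frac{\sqrt p}{p+1}T_p\\[2pt]\frac{\sqrt p}{p+1}T_p&1\end{pmatrix},
$$
where $T_p$ is the operator of level one. On the continuous spectrum $\|T_p\|\le2$, and $1-2\sqrt p/(p+1)>\frac1{20}$. Thus $J^*J\ge20^{-\omega(N)}$, and it follows that
$$
\|h_{\Eis}\|^2\le20^{\omega(N)}\|J^*h\|^2\le20^{\omega(N)}\sum_{d\mid N}\|E_dh\|^2.
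$$
There are $2^{\omega(N)}$ divisors $d$, and $40<7^2$.
\end{proof}

Twisting a member of $\mathcal F$ by a non-trivial quadratic character gives a conductor that is not square-free. So no $\pi\in\mathcal F$ is dihedral, and no two members are twists of each other. By \cite{GJ} and \cite[Theorem 4.1.2]{Ra}, the adjoint lifts $\Ad\pi$ are therefore distinct cuspidal representations of $GL_3$. For $p\nmid N$ they satisfy $\lambda_{\Ad\pi}(p)=\lambda_\pi(p^2)=\lambda_\pi(p)^2-1$.

Let $\Pi$ denote $\pi$ or $\Ad\pi$, with $\pi\in\mathcal F$. Its analytic conductor is at most $Q^{O(1)}$. We use two facts about the non-trivial zeros of $L(s,\Pi)$. The first is the local bound (see \cite[Lemma 3.1]{ST})
\begin{equation}\label{local}
\#\{\rho:|\rho-1-it|\le u\}\ll1+u\log\big(Q(2+|t|)\big)\qquad(0<u\le2).
\end{equation}
The second is the unconditional log-free density estimate of Thorner and Zaman \cite{TZ} for cuspidal representations of $GL_n$. For $n=2$ and $3$ it gives, with an absolute constant $c_1$,
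\begin{equation}\label{density}
\sum_\Pi\#\{\rho:\operatorname{Re}\rho\ge\sigma,\ |\operatorname{Im}\rho|\le2\}\ll Q^{c_1(1-\sigma)}\qquad(\tfrac12\le\sigma\le1).
\end{equation}
Put $D_\Pi(\tau)=\sum_pw_p\lambda_\Pi(p)p^{-i\tau}$. The eigenvalue of $\A$ on $\pi$ is $D_\pi(0)+D_{\Ad\pi}(0)$.

\begin{lemma}\label{zeros}
{\rm(i)} We have $D_\Pi(\tau)\ll1$ for $|\tau|\le1$. In particular $\sum_pw_p\lambda_\pi(p)^2\ll1$.

{\rm(ii)} For fixed $\epsilon>0$, there are $O_\epsilon(1)$ representations $\pi\in\mathcal F$ with $|D_\pi(0)+D_{\Ad\pi}(0)|>\epsilon$.

{\rm(iii)} We have $\int_{-1}^1\max_{\pi\in\mathcal F}|D_\pi(\tau)|\,d\tau=o(1)$.
\end{lemma}

\begin{proof}
Put $\widehat W(z)=\int W(u)e^{zu}\,du$. For $\operatorname{Re}z\le0$ this is $\ll e^{\operatorname{Re}z}(1+|z|)^{-3}$. The explicit formula gives, uniformly in $\Pi$ and in $|\tau|\le1$,
$$
D_\Pi(\tau)=-c\sum_\rho\widehat W\big((\rho-1-i\tau)\log P\big)+o(1).
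$$
The error term accounts for the higher prime powers, the primes dividing $N$ and the trivial zeros, all of which are negligible by the Kim--Sarnak bounds \cite{Ki}.

By \eqref{local}, the zeros at distance at least $1$ from $1+i\tau$ contribute $o(1)$. For $1\le B\le\log P$, there are $O(B)$ zeros within $2B/\log P$ of $1+i\tau$, because $\log Q\ll\log P$. Summing over dyadic annuli proves (i). It also shows that, for fixed $B$,
$$
D_\Pi(\tau)\ll B^{-2}+o(1)
$$
unless $L(s,\Pi)$ has a zero within $B/\log P$ of $1+i\tau$.

By \eqref{density}, the whole family has only $O_B(1)$ zeros within $B/\log P$ of the segment $[1-i,1+i]$. Taking $B$ large in terms of $\epsilon$ proves (ii). Moreover $\max_\pi|D_\pi(\tau)|\ll B^{-2}+o(1)$ outside a set of $\tau$ of measure $O_B(1/\log P)$. Since $B$ is arbitrary, this and (i) prove (iii).
\end{proof}

\begin{lemma}\label{bound}
If $\|\nabla h\|\ll Q^2$ then
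$$
\|\A h\|+\Big(\sum_pw_p\|T_ph\|^2\Big)^{1/2}\ll\|h\|+P^2\Big|\int h\Big|+Q^{-2}.
$$
\end{lemma}

\begin{proof}
We use \eqref{dec}. For the constant term and for $h_{\mathrm{high}}$ it suffices that $T_p$ and $T_{p^2}$ have norm $O(P^2)$ when $p\le P^2$. On the continuous spectrum their norms are at most $2$ and $3$. For the sum over $\mathcal F$ we use orthogonality and Lemma \ref{zeros}(i).
\end{proof}

\section{Proof of Theorem 3}

Put $g=\A\psi$, so that $g\ge0$. Suppose, for a contradiction, that $\|g\|\ge c_0>0$ along a sequence. Implied constants may now depend on $c_0$ as well. By the hypotheses and Lemma \ref{bound},
\begin{equation}\label{g}
\|g\|\ll1,\qquad\|\nabla g\|\ll Q^2,\qquad\int g\ll P^{-8},\qquad\sum_pw_p\|T_pg\|^2\ll1.
\end{equation}
The same lemma gives
$$
\|E_dg\|=\|\A E_d\psi\|\ll\|E_d\psi\|+P^{-8}=o\big(7^{-\omega(N)}\big),
$$
since $7^{\omega(N)}=Q^{o(1)}$. As $E_d$ preserves positivity, Lemma \ref{eis} shows that
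\begin{equation}\label{noeis}
\|h_{\Eis}\|=o(1)\qquad\text{uniformly for all $h$ with }|h|\le g.
\end{equation}

Let $\epsilon>0$ be a small constant, to be chosen below. Let $\mathcal E$ be the set of $O_\epsilon(1)$ representations in Lemma \ref{zeros}(ii), and put
$$
g'=g-\sum_{\pi\in\mathcal E}g_\pi,\qquad U=\sum_{\pi\in\mathcal E}|g_\pi|,\qquad\Lambda_p=\sum_{\pi\in\mathcal E}|\lambda_\pi(p)|.
$$
For $\pi\in\mathcal F\setminus\mathcal E$ we have $\|g_\pi\|\le\epsilon\|\psi_\pi\|$. So \eqref{dec}, \eqref{g} and \eqref{noeis} give $\|g'\|\le\epsilon+o(1)$. By Lemmas \ref{bound} and \ref{zeros},
\begin{equation}\label{three}
\sum_pw_p\|T_pg'\|^2\ll\epsilon^2+o(1),\qquad\|U\|\ll_\epsilon1,\qquad\sum_pw_p\Lambda_p^2\ll_\epsilon1,
\end{equation}
and the first implied constant does not depend on $\epsilon$. We also have the pointwise bound
\begin{equation}\label{dom}
T_pg\le\Lambda_pU+|T_pg'|.
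\end{equation}
We shall obtain incompatible lower and upper bounds for
$$
I(\tau)=\sum_pw_p\,p^{i\tau/2}\big\langle T_pU^{1+i\tau},\,g^{1+i\tau}\big\rangle\qquad(|\tau|\le1),
$$
where $0^{1+i\tau}$ is read as $0$.

\subsection*{The lower bound}
Choose a prime $p$ with probability $w_p$. Independently choose $x\in Y_N$ with density $g^2/\|g\|^2$. Then choose $y$ uniformly among the $p+1$ neighbors of $x$ that occur in $T_p$. For any functions $u_p\ge0$, the self-adjointness of $T_p$ and \eqref{g} give
\begin{equation}\label{mean}
\mathbb E\,\frac{\sqrt p\,u_p(y)}{g(x)}\le\frac1{\|g\|^2}\sum_pw_p\langle u_p,T_pg\rangle\ll\Big(\sum_pw_p\|u_p\|^2\Big)^{1/2}.
\end{equation}

Take $u_p=|T_pg'|$. By \eqref{three} and Markov's inequality, we may fix $\epsilon$ so small that, for large $Q$,
$$
|T_pg'(y)|\le\frac{g(x)}{2\sqrt p}
$$
with probability at least $\frac56$. Next put
$$
Z=\frac{\sqrt p\,U(y)}{g(x)}.
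$$
By \eqref{three} and \eqref{mean}, there is a constant $B\ge2$ such that each of the events $Z\le B$ and $\Lambda_p\le B$ has probability at least $\frac56$. So all three events hold with probability at least $\frac12$.

Now $x$ is also a neighbor of $y$, and $g$ is non-negative. Hence $T_pg(y)\ge g(x)/\sqrt p$. When the three events hold, \eqref{dom} therefore gives $BU(y)\ge g(x)/(2\sqrt p)$, that is, $Z\ge1/(2B)$. Writing $L=\log(2B)$, we have shown that
\begin{equation}\label{Z}
|\log Z|\le L\qquad\text{with probability at least }\tfrac12.
\end{equation}

Writing out the expectation, we see that $I(\tau)=\|g\|^2\,\mathbb E\big[(1+1/p)Z^{1+i\tau}\big]$. Integration against the Fej\'er weight gives
$$
L\int_{-1/L}^{1/L}(1-L|\tau|)\,I(\tau)\,d\tau=\|g\|^2\,\mathbb E\bigg[\Big(1+\frac1p\Big)Z\Big(\frac{\sin\big((\log Z)/2L\big)}{(\log Z)/2L}\Big)^2\bigg].
$$
The quantity in brackets is non-negative, and it is at least $\frac12e^{-L}$ when $|\log Z|\le L$. So \eqref{Z} yields
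\begin{equation}\label{lower}
\int_{-1}^1|I(\tau)|\,d\tau\ge\frac{c_0^2e^{-L}}{4L}.
\end{equation}

\subsection*{The upper bound}
Put $h=g^{1+i\tau}$ and $\mathcal B_\tau=\sum_pw_pp^{-i\tau/2}T_p$. Then
$$
|I(\tau)|=|\langle U^{1+i\tau},\mathcal B_\tau h\rangle|\le\|U\|\,\|\mathcal B_\tau h\|.
$$
We have $|h|=g$. Also $\|\nabla h\|\ll Q^2$, because $u\mapsto u^{1+i\tau}$ is $2$-Lipschitz on $[0,\infty)$.

Decompose $h$ as in \eqref{dec}. By \eqref{g}, the constant term and $h_{\mathrm{high}}$ contribute $\ll P(P^{-8}+Q^{-3})$ to $\|\mathcal B_\tau h\|$. By \eqref{noeis}, the continuous spectrum contributes $o(1)$. On $\pi\in\mathcal F$ the operator $\mathcal B_\tau$ acts by $D_\pi(\tau/2)$. Hence, uniformly for $|\tau|\le1$,
$$
I(\tau)\ll_\epsilon\max_{\pi\in\mathcal F}|D_\pi(\tau/2)|+o(1).
$$
Lemma \ref{zeros}(iii) now gives $\int_{-1}^1|I(\tau)|\,d\tau=o(1)$. This is incompatible with \eqref{lower}, and Theorem 3 is proved. \qed

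\end{document}
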